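\documentclass{llncs}
\usepackage{amsmath,amsfonts,amssymb}

\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\def\HS{{\mathrm{HS}}}
\def\op{{\mathrm{op}}}
\def\Id{{\mathrm{Id}}}
\def\dBM{{d_{\mathrm{BM}}}}

\title{Explicit normed spaces at Banach--Mazur distance $n^{1-o(1)}$
via tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Gluskin proved in 1981 that the Banach--Mazur distance between two
$n$-dimensional normed spaces can be of order $n$, the largest order allowed
by John's theorem. His spaces are random, whereas the classical concrete
examples give only order $\sqrt n$. We describe a deterministic
polynomial-time algorithm that outputs two $n$-dimensional subspaces of
$\ell_\infty^{3n}$ at distance $n^{1-o(1)}$. The construction builds on the
method of Indyk and Szarek, who obtained large almost-Euclidean subspaces as
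tensor powers of small random ones. We combine such a tensor power with an
expander code over the reals, and we control all operators between the
resulting spaces by viewing them as tensors.
\end{abstract}

\section{Introduction}

The Banach--Mazur distance between two $n$-dimensional real normed spaces is
\[
\dBM(X,Y)=\inf\{\|T\|\,\|T^{-1}\| \;:\; T\colon X\to Y
\mbox{ is a linear isomorphism}\}.
\]
By John's theorem \cite{John}, every such space is within distance $\sqrt n$
of $\ell_2^n$, and so $\dBM(X,Y)\le n$. The familiar examples fall far short
of this bound. Two spaces $\ell_p^n$ and $\ell_q^n$ are always within distance
$O(\sqrt n)$ \cite{GKM}, and so are any two spaces with $1$-symmetric bases
\cite{TJ83}. Nevertheless, Gluskin \cite{Glu} showed that there are spaces
with $\dBM(X,Y)\ge cn$, where $c>0$ is an absolute constant. His method became
a principal source of counterexamples in the local theory of Banach spaces;
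see \cite{Sz83,TJ,MTJ}.

The method does not tell us what such a pair looks like. The spaces are defined
by about $n^2$ independent random variables, and the proof is a union bound
over a net in the space of all $n\times n$ matrices. It is a long-standing
problem to find an explicit\footnote{We call a sequence of spaces explicit if
a deterministic algorithm, given $n$, lists in time $n^{O(1)}$ rational linear
inequalities that define the unit ball of the $n$-th space.} pair whose
distance is substantially larger than $\sqrt n$. We know of no explicit pair
for which a lower bound $n^{1/2+c}$ with $c>0$ has been proved.

Much more is known about the related task of constructing almost-Euclidean
subspaces of $\ell_1^N$ explicitly or with few random bits
\cite{Ind,GLR,GLW,IS}. There one has to control all vectors in one subspace.
Here one has to control all linear maps between two spaces, in both
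directions, and these maps need not respect any structure that the spaces were
given. Figure~\ref{f:table} summarizes the situation.

\begin{figure}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Spaces & Distance & Randomness\\
\hline
classical & $\ell_1^n$ and $\ell_2^n$ & $\sqrt n$ & explicit\\
\cite{Glu} & quotients of $\ell_1^{O(n)}$ & $\Omega(n)$ &
$\Theta(n^2)$ random variables\\
This paper & subspaces of $\ell_\infty^{3n}$ & $n^{1-o(1)}$ & explicit\\
\hline
\end{tabular}
\caption{Pairs of distant $n$-dimensional spaces. No distance exceeds $n$.}
\label{f:table}
\end{center}
\end{figure}

\paragraph{Our result} We give an explicit pair that attains the optimal
exponent.

\begin{theorem}\label{main}
There are an absolute constant $C$ and a deterministic algorithm that, given a
sufficiently large integer $n$, computes in time $n^{O(1)}$ rational bases of
two $n$-dimensional subspaces $X,Y\subset\ell_\infty^{3n}$ such that
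\[
\dBM(X,Y)\ \ge\ n^{\,1-C/\sqrt{\log\log n}} .
\]
\end{theorem}

The dual spaces are at the same distance, and their unit balls are polytopes
with $O(n)$ vertices, like those of Gluskin. Our bound is smaller than his by
a factor $n^{o(1)}$, and we do not know how to remove this factor.

\paragraph{Overview of techniques} Indyk and Szarek \cite{IS} used the fact
that the constant comparing the $L_1$ and $L_2$ norms on a subspace is
multiplicative under tensor products. A small random subspace thus generates
a large subspace of comparable quality. We apply their argument to the $L_q$
and $L_2$ norms, with $q$ slightly above $2$, and start from a subspace so
small that it can be found by exhaustive search. The result is a subspace
$V\subset\R^N$ of dimension $N^{1-o(1)}$ whose vectors have little $\ell_2$
mass on any small set of coordinates.

The second ingredient is a sparse version of a tensor square. The tensor
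square of a subspace of $\R^d$ consists of the functions on the edges of
$K_{d,d}$ whose restriction to the edges at each vertex lies in that subspace.
Replacing $K_{d,d}$ by an expander gives a Tanner code $E\subset\R^N$
\cite{Tan}. Such codes were analyzed over the reals in \cite{GLR,GLW}. Ours has
dimension close to $N$. Up to padding, the two spaces of Theorem~\ref{main} are
\[
E\qquad\mbox{and}\qquad F=E^\perp+V,
\]
both with the norm of $\ell_\infty^N$.

A contraction between these spaces extends to a matrix $W$ whose rows have
$\ell_1$ norm at most $1$. As in the probabilistic theory \cite{MTJ}, we aim to
write such operators as the sum of a part of low rank and a part of small
Hilbert--Schmidt norm. The reasons are different in the two directions. If $W$
maps $F$ into $E$, we use that $E$ is nearly Euclidean in $\ell_1^N$ and is
defined by short equations. If $W$ maps $E$ into $F$, then $W$ is orthogonal
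to the tensor product $F^\perp\otimes E$. Both factors have small codimension,
and we show that a suitable correction of $W$ is nearly \emph{contained} in
this tensor product. It must therefore be small.

The correction minimizes a weighted $\ell_2$ norm, with a weight built by a
variant of the iteration of Rubio de Francia \cite{RdF}. This step was
suggested by $K$-closedness in interpolation theory \cite{Kis} and by the use
of closed sets in the study of product codes \cite{KP}. No results from these
papers are needed.

\section{Tensoring and operators on subspaces of $\ell_\infty$}

We first fix the notation and the setting. The estimates of this section are
deterministic; objects satisfying their hypotheses are built in
Section~\ref{s:constr}.

\paragraph{Norms and flatness} For a finite set $I$ and $x\in\R^I$, we write
$\|x\|_p$ for the $\ell_p$ norm and $\|x\|_{L_p}$ for the $p$-norm with respect
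to the uniform probability on $I$. The restriction of $x$ to $S\subset I$ is
$x_S$, and vectors are multiplied coordinatewise. The orthogonal projection
onto a subspace $G$ is $P_G$. For a matrix $W$, we denote by $\|W\|_\op$ its
operator norm on $\ell_2$ and by $\|W\|_\HS$ its Hilbert--Schmidt norm. Its
operator norm on $\ell_\infty$, which is the largest $\ell_1$ norm of a row, is
$\|W\|_{\infty\to\infty}$. Logarithms are natural.

For $\theta>0$, call a subspace $G\subset\R^I$ \emph{$\theta$-flat} if
\[
\|x_S\|_2\le\tfrac1{20}\|x\|_2\qquad
\mbox{whenever $x\in G$ and $|S|\le\lceil\theta|I|\rceil$.}
\]
Suppose that this holds and that $\mu\in[0,1]^I$ has mean at most $\theta$.
Then $\|\mu x\|_2^2\le\sum_i\mu_ix_i^2\le\|x\|_2^2/400$ for $x\in G$. Taking
adjoints, we get
\begin{equation}\label{e:flat}
\|P_G(\mu y)\|_2\le\tfrac1{20}\|y\|_2\qquad\mbox{for all }y\in\R^I .
\end{equation}

\paragraph{Tensor products} If $U\subset\R^I$ and $U'\subset\R^{I'}$ are
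subspaces, we identify $U\otimes U'$ with the space of $I\times I'$ matrices
that have all columns in $U$ and all rows in $U'$. For $q\ge2$, let
$\Lambda_q(U)$ be the least constant such that
$\|f\|_{L_q}\le\Lambda_q(U)\|f\|_{L_2}$ on $U$. The following counterpart of
\cite[Proposition~1]{IS} will be our source of large flat subspaces. The
argument goes back at least to \cite{Bon,Bec}.

\begin{lemma}\label{l:tensor}
$\Lambda_q(U\otimes U')\le\Lambda_q(U)\Lambda_q(U')$.
\end{lemma}
\begin{proof}
Let $f=f(x,y)\in U\otimes U'$. We use the definition of $\Lambda_q(U)$ for each
$y$, then Minkowski's integral inequality, and then the definition of
$\Lambda_q(U')$ for each $x$:
\begin{align*}
\|f\|_{L_q}&\le\Lambda_q(U)\,\big\|\,\|f\|_{L_2(dx)}\big\|_{L_q(dy)}\\
&\le\Lambda_q(U)\,\big\|\,\|f\|_{L_q(dy)}\big\|_{L_2(dx)}
\le\Lambda_q(U)\Lambda_q(U')\|f\|_{L_2}.
\end{align*}
This is the required bound. \qed
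\end{proof}

\paragraph{The setting} Let $\Omega$ be the edge set of a $d$-regular
bipartite multigraph, and let $N=|\Omega|$. A \emph{$1$-line} is the set of
edges at a left vertex, a \emph{$2$-line} is the set of edges at a right
vertex, and the only \emph{$3$-line} is $\Omega$ itself. Let $A_i$ be the
operator on $\R^\Omega$ that averages over $i$-lines.

Suppose that each line $I$ carries a subspace $G_I\subset\R^I$, and write
$V=G_\Omega$. Let $Q_i$ be the orthogonal projection onto the direct sum of the
$G_I$ over all $i$-lines. For the rest of this section we assume the following,
with parameters $0<\theta,\theta'\le1/2$, $B\ge1$ and
$0<\lambda\le(8B^2)^{-2}$.
\begin{itemize}
\item[(a)] $V$ is $\theta'$-flat, and $G_I$ is $\theta$-flat for all $1$-lines
and $2$-lines $I$.
\item[(b)] For all $1$-lines and $2$-lines $I$ and all $y\in\R^I$,
\[
\|y\|_2\le B\big(d^{-1/2}\|y\|_1+\|P_{G_I}y\|_2\big).
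\]
\item[(c)] $\|Q_iQ_j\|_\op\le1/4$ for $i\ne j$.
\item[(d)] $\|A_1A_2-A_3\|_\op\le\lambda$.
\end{itemize}
Let $t$ be the least integer with $\lambda^{t/2}<1/N$, and put
\begin{equation}\label{e:param}
\Delta=2B\lambda^{-1/2}(5B)^t,\qquad \Gamma=8\,\theta^{-2t-1}/\theta' .
\end{equation}
The two subspaces of interest are
\[
E=\ker Q_1\cap\ker Q_2,\qquad F=E^\perp+V .
\]
If $u_i$ lies in the range of $Q_i$ for $i=1,2,3$, then (c) gives
$\|u_1+u_2+u_3\|_2^2\ge\frac12\sum_i\|u_i\|_2^2$. Thus $F$ is the direct sum of
the three ranges, and $E^\perp$ is the direct sum of the first two. Since
$F\supset E^\perp$, it follows that
\begin{equation}\label{e:dim}
\dim(E\cap F)=\dim F-\dim E^\perp=\dim V .
\end{equation}
Writing $P_Fx=u_1+u_2+u_3$, we have
$\|P_Fx\|_2^2=\sum_i\langle Q_ix,u_i\rangle$. The Cauchy--Schwarz inequality,
and the same argument for $E^\perp$, now yield
\begin{equation}\label{e:gap}
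\|P_Fx\|_2^2\le2\sum_{i=1}^3\|Q_ix\|_2^2,\qquad
\|x-P_Ex\|_2^2\le2\sum_{i=1}^2\|Q_ix\|_2^2 .
\end{equation}

We need two more lemmas. The first says, in a form stable under errors, that
$E$ is nearly Euclidean in $\ell_1^N$. Its proof is the spread-boosting
argument of \cite{GLR,GLW}.

\begin{lemma}\label{l:euclid}
For all $x\in\R^\Omega$,
\[
\|x\|_2\le\Delta\big(N^{-1/2}\|x\|_1+\|Q_1x\|_2+\|Q_2x\|_2\big).
\]
\end{lemma}
\begin{proof}
Let $\delta=1/(4B^2)$. If $I$ is a $1$-line or a $2$-line, $y\in\R^I$, and
$|S\cap I|\le\delta d$, then
$d^{-1/2}\|y\|_1\le\sqrt\delta\,\|y\|_2+\|y_{I\setminus S}\|_2$. Hence, by (b),
\begin{equation}\label{e:local}
\|y\|_2\le2B\big(\|y_{I\setminus S}\|_2+\|P_{G_I}y\|_2\big).
\end{equation}
For $S\subset\Omega$ put
$e(S)=\|x_{\Omega\setminus S}\|_2+\|Q_1x\|_2+\|Q_2x\|_2$.

Suppose that $|S|\le\lambda\delta N$. For $i=1,2$, let $D_i$ be the union of
the $i$-lines containing more than $\delta d$ elements of $S$, and let
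$S'=D_1\cap D_2$. Then $|D_i|\le|S|/\delta$, and (d) gives
\[
|S'|=\langle\mathbf 1_{D_1},A_1A_2\mathbf 1_{D_2}\rangle
\le\frac{|D_1||D_2|}{N}+\lambda\sqrt{|D_1||D_2|}
\le\frac{2\lambda}{\delta}|S|\le\sqrt\lambda\,|S| .
\]
Taking the $\ell_2$ sum of (\ref{e:local}) over the $i$-lines outside $D_i$,
we get
\[
\|x_{\Omega\setminus D_i}\|_2\le
2B\big(\|x_{\Omega\setminus S}\|_2+\|Q_ix\|_2\big).
\]
Therefore $e(S')\le5B\,e(S)$.

Start with $S=\{j:|x_j|>\|x\|_1/(\lambda\delta N)\}$. This set has at most
$\lambda\delta N$ elements, and
$\|x_{\Omega\setminus S}\|_2\le(\lambda\delta N)^{-1/2}\|x\|_1$. After $t$
steps $S\mapsto S'$ the set is empty. So
$\|x\|_2\le e(\emptyset)\le(5B)^te(S)$, which proves the lemma. \qed
\end{proof}

Call a nonnegative vector $\phi\in\R^\Omega$ \emph{regular} if its mean on
each $1$-line and each $2$-line is at most $1+\theta$ times its minimum on that
line, and its mean on $\Omega$ is at most $1+\theta'$ times its minimum on
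$\Omega$.

Multiplication by a regular vector nearly preserves the equations on each
line. Indeed, let $\phi$ be regular and positive, let $I$ be any line, and let
$b=\min_I\phi$. On $I$ we have $\phi z=bz+\mu\cdot\phi z$, where
$\mu=1-b/\phi$ satisfies $0\le\mu\le\min\{1,\phi/b-1\}$. By (a) and
(\ref{e:flat}),
\begin{equation}\label{e:mult}
\|P_{G_I}(\phi z)_I\|_2\le\tfrac1{20}\|(\phi z)_I\|_2+b\,\|P_{G_I}z_I\|_2
\qquad\mbox{for all }z\in\R^\Omega .
\end{equation}
The next lemma provides regular majorants. They depend linearly on the data,
which will allow us to tensor the construction.

\begin{lemma}\label{l:weight}
There is an $\Omega\times\Omega$ matrix $R$ with positive entries, diagonal
entries at least $1$ and column sums at most $\Gamma$, such that $Rg$ is
regular for every $g\ge0$.
\end{lemma}
\begin{proof}
Consider the words $w$ of length $0\le|w|\le2t$ in which the letters $1$ and
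$2$ alternate. Let $A_w$ be the corresponding product of $A_1$'s and $A_2$'s,
with $A_\emptyset=\Id$. Set
\[
R=\sum_w\theta^{-|w|}A_w+aA_3,\qquad a=4\,\theta^{-2t-1}/\theta' .
\]
The matrices $A_w$ are doubly stochastic and
$\sum_w\theta^{-|w|}\le4\theta^{-2t}\le\theta'a$. This gives the assertions
about the entries and the column sums. If $g\ge0$ has mean $\bar g$, it also
shows that $Rg$ has mean at most $(1+\theta')a\bar g$ and minimum at least
$a\bar g$.

Now fix $i\in\{1,2\}$. Let $\psi$ be the sum of $\theta^{-|w|}A_wg$ over the
words of length less than $2t$ that do not begin with $i$, including the empty
word. Let $w^*$ be the word of length $2t$ that does not begin with $i$. Then
\[
Rg=\big(\psi+\theta^{-1}A_i\psi\big)+\big(\theta^{-2t}A_{w^*}g+a\bar g\big).
\]
On an $i$-line $A_i\psi$ is constant, and the first bracket has mean
$(1+\theta)\theta^{-1}A_i\psi$ and minimum at least $\theta^{-1}A_i\psi$. By
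(d), $\|A_{w^*}-A_3\|_\op\le\lambda^t\le1/N$, so the entries of $A_{w^*}$ are
at most $2/N$. The second bracket thus lies between $a\bar g$ and
$(1+\theta)a\bar g$ everywhere. Each bracket satisfies the required condition
on $i$-lines, and hence so does their sum. \qed
\end{proof}

We come to the two main estimates, one for each direction. In both, $W$ is an
$\Omega\times\Omega$ matrix with columns $W_j$, and $h$ is an integer with
$1\le h\le N$.

\begin{proposition}\label{p:FE}
If $\|W\|_{\infty\to\infty}\le1$ and $W(F)\subset E$, then $W=M+J$, where
\[
\|M\|_\HS\le\Delta\sqrt{N/h}+2\Delta^2\sqrt d,\qquad \mathrm{rank}\,J\le h .
\]
\end{proposition}
\begin{proof}
Let $i\in\{1,2\}$. The matrix $Q_iW$ vanishes on $F\supset E^\perp$, so its
rows lie in $E$. A row of $Q_i$ has at most $d$ nonzero entries and $\ell_2$
norm at most $1$. Hence the rows of $Q_iW$ have $\ell_1$ norm at most
$\sqrt d$. By Lemma~\ref{l:euclid} they have $\ell_2$ norm at most
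$\Delta\sqrt{d/N}$, and so $\|Q_iW\|_\HS\le\Delta\sqrt d$.

Obtain $M$ from $W$ by replacing the $h$ columns of largest $\ell_1$ norm with
zeros. Since $\sum_j\|W_j\|_1\le N$, we have $\|M_j\|_1\le N/h$ for all $j$,
and therefore $\sum_j\|M_j\|_1^2\le N^2/h$. Applying Lemma~\ref{l:euclid}
again, this time to the columns of $M$, gives
\[
\|M\|_\HS\le\Delta\big(\sqrt{N/h}+\|Q_1W\|_\HS+\|Q_2W\|_\HS\big),
\]
and the claim follows. \qed
\end{proof}

\begin{proposition}\label{p:EF}
If $\|W\|_{\infty\to\infty}\le1$ and $W(E)\subset F$, then $P_EWP_E=M+J$, where
\[
\|M\|_\HS\le3\Gamma\sqrt{N/h},\qquad \mathrm{rank}\,J\le h .
\]
\end{proposition}
\begin{proof}
We may assume that $W\ne0$. Let $|W|$ be the matrix of absolute values of the
entries of $W$, and let $\Phi=R\,|W|\,R^{\mathsf T}$, with $R$ from
Lemma~\ref{l:weight}. All rows and all columns of $\Phi$ are regular and
positive. Moreover, $\Phi_{ij}\ge|W_{ij}|$ and
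$\sum_{i,j}\Phi_{ij}\le\Gamma^2N$.

Let $b_j$ be the smallest entry in the $j$-th column of $\Phi$, so that
$\sum_jb_j\le\Gamma^2$. Let $H\subset\Omega$ consist of $h$ indices with the
largest $b_j$. Then $b_j\le\Gamma^2/h$ for $j\notin H$. Consider the space of
matrices
\[
\mathcal K=(E^\perp\otimes\R^\Omega)+(\R^\Omega\otimes E^\perp)
+(V\otimes\R^H).
\]
Every $K\in\mathcal K$ maps $E$ into $F$. Also, $P_EKP_E$ has rank at most
$h$, because only the third summand contributes to it.

Let $W'$ minimize $\sum_{i,j}(W'_{ij})^2/\Phi_{ij}$ over the affine space
$W+\mathcal K$. We will prove that $\|W'\|_\HS\le3\Gamma\sqrt{N/h}$. The
proposition then holds with $M=P_EW'P_E$.

Put $Z_{ij}=W'_{ij}/\Phi_{ij}$. By minimality, $Z$ is orthogonal to
$\mathcal K$. That is, $Z\in E\otimes E$, and $Q_3Z_j=0$ for $j\in H$.
Comparing $W'$ with $W$, we also get
\begin{equation}\label{e:energy}
\sum_{i,j}\Phi_{ij}Z_{ij}^2\le\sum_{i,j}W_{ij}^2/\Phi_{ij}
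\le\sum_{i,j}|W_{ij}|\le N .
\end{equation}
Each row and each column of $W'$ is the product of a regular vector and a
vector in $E$. When we apply (\ref{e:mult}) to it on a $1$-line or a $2$-line,
the last term vanishes. Consequently,
\begin{equation}\label{e:q12}
\|Q_iW'\|_\HS\le\tfrac1{20}\|W'\|_\HS,\qquad
\|W'Q_i\|_\HS\le\tfrac1{20}\|W'\|_\HS\qquad(i=1,2).
\end{equation}
Next, apply (\ref{e:mult}) to the columns of $W'$ on the $3$-line. The last
term vanishes for $j\in H$. For the remaining columns, (\ref{e:energy}) gives
\[
\sum_{j\notin H}b_j^2\|Z_j\|_2^2\le
\frac{\Gamma^2}{h}\sum_{i,j}\Phi_{ij}Z_{ij}^2\le\frac{\Gamma^2N}{h}.
\]
Hence
\begin{equation}\label{e:q3}
\|Q_3W'\|_\HS\le\tfrac1{20}\|W'\|_\HS+\Gamma\sqrt{N/h}.
\end{equation}

Finally, $W'$ maps $E$ into $F$, and therefore
\[
W'=P_FW'+(\Id-P_F)\,W'\,(\Id-P_E).
\]
The two terms are orthogonal to each other. We apply the first inequality of
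(\ref{e:gap}) to the columns of $W'$ and the second to its rows. Together with
(\ref{e:q12}) and (\ref{e:q3}), this yields
\begin{align*}
\|W'\|_\HS^2&\le2\sum_{i=1}^3\|Q_iW'\|_\HS^2+2\sum_{i=1}^2\|W'Q_i\|_\HS^2\\
&\le\frac{12}{400}\|W'\|_\HS^2+\frac{4\Gamma^2N}{h}.
\end{align*}
The required bound on $\|W'\|_\HS$ follows. \qed
\end{proof}

\section{The construction}\label{s:constr}

It remains to satisfy (a)--(d) explicitly, with $\Delta$, $\Gamma$, $d$ and
$N/\dim V$ all of size $N^{o(1)}$. Probability is used only to show that a
search in a very small dimension succeeds.

\subsection{Small random subspaces}

Let $\Xi$ be a $d\times k$ matrix with independent standard Gaussian entries.
We use three classical facts.
\begin{itemize}
\item For $u>0$, each of the events
\[
\max_{\|x\|_2=1}\|\Xi x\|_2>\sqrt d+\sqrt k+u,\qquad
\min_{\|x\|_2=1}\|\Xi x\|_2<\sqrt d-\sqrt k-u
\]
has probability at most $e^{-u^2/2}$ \cite{DS}.
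\item If $\alpha\in(0,1)$ is fixed and $k=\lceil\alpha d\rceil$, then, with
probability tending to $1$ as $d\to\infty$, all $y\in\ker\Xi^{\mathsf T}$
satisfy $\|y\|_2\le C(\alpha)d^{-1/2}\|y\|_1$ \cite{Kas,GG}.
\item For $2\le q\le4$, Chevet's inequality gives
$\E\|\Xi\colon\ell_2^k\to\ell_q^d\|\le\sqrt k+2d^{1/q}$ \cite{Gor}.
\end{itemize}

\begin{lemma}\label{l:small}
There are absolute constants $\theta\in(0,1/2]$ and $B\ge1$ with the following
property. Let $d$ be even and sufficiently large, let $\beta=(\log d)^{-1/2}$,
and let $1/q=1/2-\beta$. Then one can find, deterministically in time
$\exp(O(d^2\log d))$, rational bases of subspaces $G,U\subset\R^d$ such that
\begin{enumerate}
\item[\rm(i)] $\dim G\le d/10$, and $G$ is $\theta$-flat;
\item[\rm(ii)] $\|y\|_2\le B(d^{-1/2}\|y\|_1+\|P_Gy\|_2)$ for all $y\in\R^d$;
\item[\rm(iii)] the restriction of any $x\in G$ to the last $d/2$ coordinates
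has $\ell_2$ norm at most $\|x\|_2/8$;
\item[\rm(iv)] $\dim U\ge d^{1-2\beta}$ and $\Lambda_q(U)\le B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $k=\lceil10^{-5}d\rceil$. With probability tending to $1$, the upper and
lower halves of $\Xi$ have all singular values in $[0.6\sqrt d,0.8\sqrt d]$,
and $\ker\Xi^{\mathsf T}$ satisfies the second fact. If $\theta$ is a small
enough constant, then also, with probability tending to $1$, every submatrix
with $\lceil\theta d\rceil$ rows has norm at most $0.01\sqrt d$. This follows
from the first fact with $u=0.003\sqrt d$ and a union bound.

Fix such a matrix $\Xi$. Let $D$ be the diagonal operator that divides the last
$d/2$ coordinates by $20$, and let $G$ be the range of $D\Xi$. As
$\|D\Xi x\|_2\ge0.6\sqrt d\,\|x\|_2$, flatness holds with $1/60$ in place of
$1/20$, and (iii) holds with $1/15$ in place of $1/8$. On
$G^\perp=D^{-1}\ker\Xi^{\mathsf T}$ we have $\|y\|_2\le C'd^{-1/2}\|y\|_1$,
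where $C'=20\,C(10^{-5})$. Applying this to $y-P_Gy$ gives (ii) with constant
$C'+1$.

For (iv), take $k=\lceil d^{2/q}\rceil=\lceil d^{1-2\beta}\rceil=o(d)$. With
positive probability, $\|\Xi x\|_q\le8d^{1/q}\|x\|_2$ and
$\|\Xi x\|_2\ge\frac12\sqrt d\,\|x\|_2$ for all $x$. The range $U$ of such a
matrix has $\Lambda_q(U)\le16$.

Choose an integer $B\ge2\max\{C'+1,16\}$, so that all the norm inequalities
hold with a constant factor to spare. Each of them compares quantities that are
$O(d)$-Lipschitz in a unit vector and in an orthonormal basis of the subspace.
They therefore persist, still with room to spare, if the bases are rounded to
multiples of $d^{-10}$. For the same reason they can be certified by
approximate evaluation on a $d^{-10}$-net of the sphere. There are
$\exp(O(d^2\log d))$ rounded bases, and each is tested in time
$\exp(O(d\log d))$. \qed
\end{proof}

\subsection{The spaces $X$ and $Y$}

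Let $n$ be large. Let $d=2\cdot16^s$, where $s$ is the largest integer for
which $d\le(\log n)^{1/3}$. Lemma~\ref{l:small} supplies $G$ and $U$ in time
$n^{o(1)}$. Put
\[
k=\dim G,\qquad m=\lfloor n/(d-2k)\rfloor,\qquad N=md,\qquad
r=\lfloor\log m/\log d\rfloor .
\]
Note that $n/2\le N\le2n$.

For every large $m$ one can construct, deterministically in polynomial time, a
$16$-regular graph on $m$ vertices whose nontrivial eigenvalues have absolute
value at most $8$ \cite{Alon}. Take a left and a right copy of its vertex set.
For each walk of length $s$, join the left copy of its first vertex to the
right copy of its last vertex by one red edge and one blue edge. The resulting
bipartite multigraph is $d$-regular and has $N$ edges. It satisfies (d) with
$\lambda=2^{-s}=(d/2)^{-1/4}$, and $\lambda\le(8B^2)^{-2}$ for large $n$.

Put a copy of $G$ on each $1$-line, listing the red edges first, and on each
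$2$-line, listing the blue edges first. Choose a perfect matching of the
multigraph and identify $d^r\le m$ of its edges with $\{1,\dots,d\}^r$. Let
\[
V=U\otimes U\otimes\cdots\otimes U\qquad(r\mbox{ factors}),
\]
extended by zero to the other edges.

We check the remaining hypotheses. Condition (b) is (ii). By (iii), a unit
vector in the range of $Q_1$ has norm at most $1/8$ on the blue edges, and a
unit vector in the range of $Q_2$ has norm at most $1/8$ on the red edges.
Hence $\|Q_1Q_2\|_\op\le1/4$. A vector in $V$ has at most one nonzero
coordinate on each $1$-line and each $2$-line. Flatness of $G$ gives
$\|P_Ge_j\|_2\le1/20$ for each standard basis vector $e_j$, so
$\|Q_iQ_3\|_\op\le1/20$ for $i=1,2$. This proves (c). Finally, H\"older's
inequality and Lemma~\ref{l:tensor} show that
\[
\|f_S\|_2\le(|S|/d^r)^{\beta}B^r\|f\|_2\qquad(f\in V,\ S\subset\Omega).
\]
Thus (a) holds with $\theta'=\lfloor d^r(20B^r)^{-1/\beta}\rfloor/N$.

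To estimate the parameters, write $L=n^\beta$. Then $d\le L$ and
$d^r\ge N/d^2$. Both $r$ and $t$ are $O(\log n/\log d)=O(\beta^2\log n)$, and
in particular $B^{r/\beta}\le L^{O(1)}$. So $\theta'\ge L^{-O(1)}$ for large
$n$. By (\ref{e:param}) and (iv),
\begin{equation}\label{e:sizes}
\Delta\le L^{O(1)},\qquad\Gamma\le L^{O(1)},\qquad
v:=\dim V\ge d^{\,r(1-2\beta)}\ge n/L^{O(1)} .
\end{equation}

The ranges of $Q_1$ and $Q_2$ have dimension $mk$ each. Therefore
$\dim E=m(d-2k)$, so that $0\le n-\dim E<d$, and $\dim F\le m(2k+1)\le n$.
Give $E$ and $F$ the norm of $\ell_\infty^N$, and define
\[
X=F\oplus_\infty\ell_\infty^{\,n-\dim F},\qquad
Y=E\oplus_\infty\ell_\infty^{\,n-\dim E}.
\]
These are $n$-dimensional subspaces of $\ell_\infty^{3n}$. Rational bases for
them are found in polynomial time by Gaussian elimination.

\medskip\noindent{\em Proof of Theorem~\ref{main}.}
Let $T\colon X\to Y$ be an isomorphism. Let $T_1\colon F\to E$ and
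$T_2\colon E\to F$ be the blocks of $T$ and $T^{-1}$ corresponding to the first
summands. Then $\|T_1\|\le\|T\|$ and $\|T_2\|\le\|T^{-1}\|$. The operator
$\Id_F-T_2T_1$ factors through the second summand of $Y$, so its rank is less
than $d$. Using the Hahn--Banach theorem in each coordinate, extend $T_1$ and
$T_2$ to operators $W^{(1)}$ and $W^{(2)}$ on $\ell_\infty^N$ with the same
norms.

Apply Propositions~\ref{p:FE} and~\ref{p:EF}, after scaling, with
$h=\lfloor v/8\rfloor$. In view of (\ref{e:sizes}) we obtain
\[
W^{(1)}=M^{(1)}+J^{(1)},\qquad P_EW^{(2)}P_E=M^{(2)}+J^{(2)},
\]
where $J^{(1)}$ and $J^{(2)}$ have rank at most $h$ and
\[
\|M^{(1)}\|_\HS\le L^{O(1)}\|T\|,\qquad
\|M^{(2)}\|_\HS\le L^{O(1)}\|T^{-1}\| .
\]
Let
\[
E_0=\{x\in E\cap F:\ T_2T_1x=x,\ \ J^{(1)}x=0,\ \ J^{(2)}T_1x=0\}.
\]
By (\ref{e:dim}), $\dim E_0\ge v-d-2h\ge v/2$. For $x\in E_0$,
\[
M^{(2)}M^{(1)}x=M^{(2)}T_1x=P_ET_2T_1x=P_Ex=x .
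\]
It follows that
\[
\frac v2\le\mathrm{tr}\big(M^{(2)}M^{(1)}P_{E_0}\big)
\le\|M^{(2)}\|_\HS\|M^{(1)}\|_\HS\le L^{O(1)}\|T\|\,\|T^{-1}\| .
\]
Hence $\dBM(X,Y)\ge n/L^{O(1)}=n^{1-O(\beta)}$. Since
$\beta=O(1/\sqrt{\log\log n})$, the theorem is proved. \qed

\end{document}
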